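\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\bs}{\backslash}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[$GL(4)\times GL(2)$ $L$-functions at and near special points]{The second moment of $GL(4)\times GL(2)$ $L$-functions at and near special points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a Hecke--Maass cusp form for $SL(4,\Z)$. Chandee and Li bounded the second moment of $L(u_j\times\phi,\frac12+it_j)$ over $t_j\le T$ by $T^{2+\epsilon}$. We show that, with harmonic weights, it is $O(T^2\log T)$, and asymptotically at most twice its conjectured value. We prove the conjectured leading term after an average over a segment of the critical line barely longer than $1/\log T$. The main estimate holds in every rank, and gives bounds of the conjectured order for $GL(2n)\times GL(n)$. All results are unconditional.
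\end{abstract}
\maketitle

\section{Introduction}
The second moment of a family of $L$-functions becomes delicate once the square root of the conductor is as large as the family. This paper concerns one such case. Fix a Hecke--Maass cusp form $\phi$ for $SL(4,\Z)$, with coefficients $A(m_1,m_2,m_3)$ and $A(1,1,1)=1$. Let $u_j$ run over a basis of Hecke--Maass cusp forms for $SL(2,\Z)$, with eigenvalues $1/4+t_j^2$, and put $s_j=\frac12+it_j$. These special points entered the subject through the deformation theory of Phillips and Sarnak \cite{PS}. Half of the gamma factors of $L(u_j\times\phi,s)$ have bounded argument at $s_j$, so the conductor is about $t_j^4$, while about $T^2$ forms have $t_j\le T$.

Luo \cite{Luo} bounded the sixth and eighth moments of $L(u_j,s_j)$ by $T^{9/4+\epsilon}$ and $T^{5/2+\epsilon}$. Young \cite{Y} improved the first bound to $T^{2+\epsilon}$, and proved the same for the second moment on $GL(3)\times GL(2)$. Chandee and Li \cite{CL} then established
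\begin{equation}\label{CLbound}
\sum_{t_j\le T}|L(u_j\times\phi,s_j)|^2\ll T^{2+\epsilon}.
\end{equation}
Qi and Qiao \cite{QQ} found another proof. L.~Li \cite{LL} obtained the bound $T^\epsilon(T\Delta+T^{d/2})$ for $\phi$ on $GL(d)$ and $T\le t_j\le T+\Delta$, which for $d=4$ is again \eqref{CLbound}.

We replace $T^\epsilon$ by the expected power of $\log T$. Let $\omega_j=2/L(\mathrm{sym}^2u_j,1)$ be the harmonic weight, so that $\sum_{t_j\le T}\omega_j\sim T^2/\pi^2$. The diagonal terms predict that the weighted moment is asymptotic to $\mathfrak c\,T^2\log T$, where
$$\mathfrak c=\frac{4\mathfrak a}{\pi^2},\qquad \mathfrak a=\operatorname*{Res}_{s=1}\sum_{\ell,n\ge1}\frac{|A(1,\ell,n)|^2}{(\ell^2n)^s}>0.$$

\begin{thm}\label{T1}
As $T\to\infty$,
$$\sum_{t_j\le T}\omega_j|L(u_j\times\phi,s_j)|^2\le(2\mathfrak c+o(1))\,T^2\log T.$$
\end{thm}

X.~Li \cite{Li1} proved that $L(\mathrm{sym}^2u_j,1)\ll\exp((\log t_j)^{1/4+\epsilon})$. Hence the unweighted sum in \eqref{CLbound} is $\ll T^2\exp((\log T)^{1/4+\epsilon})$.

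A very short average removes the factor $2$ and turns the inequality into an asymptotic formula. Write $\widehat w(y)=\int w(u)e^{iuy}du$.

\begin{thm}\label{T2}
Fix $h\in C_c^\infty(0,\infty)$ with $h\ge0$, and $w\in C_c^\infty(\R)$ with $\int|w|^2=1$. Put $h_0=2\int xh(x)\,dx$. Uniformly for $1\le H\le\log T$,
\begin{multline*}
\sum_j\omega_jh\Big(\frac{t_j}T\Big)\int_\R\Big|L\Big(u_j\times\phi,s_j+\frac{iy}H\Big)\Big|^2|\widehat w(y)|^2\frac{dy}{2\pi}\\
=\mathfrak c\,h_0T^2\log T+O\big(T^2(H+\log\log T)\big).
\end{multline*}
\end{thm}

The main term dominates whenever $H=o(\log T)$. We do not obtain an asymptotic formula, or a lower bound, at $s_j$ itself. What is missing is cancellation in the cross term of the approximate functional equation \eqref{AFE}, whose root number oscillates like $t_j^{-8it_j}$.

The estimate behind both theorems is not special to $GL(4)$ or to level one. Let $\mathfrak F_n(q)$ be the set of cuspidal representations of $GL(n)$ over $\Q$ of conductor $q$, with central character trivial on $\R_{>0}$. If $L(\sigma,s)$ has archimedean parameters $\mu_i$ and local roots $\beta_{p,i}$, put
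$$C(\sigma,t)=q\prod_i(1+|\mu_i+it|),\qquad \mathfrak r(\sigma)=\operatorname*{Res}_{s=1}\prod_p\prod_{i,j}\big(1-\beta_{p,i}\overline{\beta_{p,j}}\,p^{-s}\big)^{-1}.$$

\begin{thm}\label{T3}
Let $n\ge2$ and $d\ge n+2$, and let $\phi$ be a Hecke--Maass cusp form for $SL(d,\Z)$. For $Q\ge2$ put
$$\mathfrak M_q(Q)=\sum_{\sigma\in\mathfrak F_n(q)}\frac1{\mathfrak r(\sigma)}\int_{C(\sigma,t)\le Q}|L(\sigma\times\phi,\tfrac12+it)|^2\,dt.$$
If $d\le2n$, then $\mathfrak M_q(Q)\ll Q^n\log Q$ uniformly in $q$. If $d\le2n+2$, then $\sum_q\mathfrak M_q(Q)\ll Q^{n+1}\log Q$.
\end{thm}

The expected sizes of the two families are $Q^n$ and $Q^{n+1}$. Convexity gives $|L|^2\ll Q^{d/2+\epsilon}$, so a larger $d$ in either statement would break the convexity barrier. For $n=2$ and $q=1$ the family consists mostly of the points $t=\pm t_j+O(1)$. The closest earlier result in the level aspect is the eighth moment for $\Gamma_1(q)$ in \cite{CL2}. Blomer \cite{B} and Jana \cite{J} used periods to study second moments on $GL(n)\times GL(n)$.

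In \S\ref{S2}--\S\ref{S4} we reduce Theorems \ref{T1} and \ref{T2} to Lemma \ref{arcs}, a bound without any loss for exponential sums on major arcs. Its proof is outlined in \S\ref{outline} and given in \S\ref{S5}--\S\ref{S7}. Theorem \ref{T3} is proved in \S\ref{S8}.

Several ideas are borrowed. We treat the Bessel integral as Young \cite{Y} and Qi \cite{Qi} do. Averaging along the critical line to remove unbalanced terms goes back to \cite{CIS}, and an upper bound is used for the longest sums in \cite{CLMR,Li2}. The self-improving inequality of \S\ref{S6} is in the spirit of \cite{HB,Li2}.

\section{Initial setup}\label{S2}
Write
$$L_j(s)=L(u_j\times\phi,s)=\sum_{\ell,n\ge1}\frac{A(1,\ell,n)\lambda_j(n)}{(\ell^2n)^s}=\sum_{m\ge1}\frac{c_j(m)}{m^s}.$$
This function is entire, and $c_j(m)\ll m$. Its gamma factor is $\gamma_j(s)=\prod_{i\le4}\prod_\pm\Gamma_\R(s+\mathfrak d_j\pm it_j-\alpha_i)$, where $\mathfrak d_j\in\{0,1\}$ is a parity and $|\Re\alpha_i|\le\frac12-\frac1{17}$ by \cite{LRS}. We put the functional equation in the form
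\begin{equation}\label{FE}
L_j(s_j+z)=\varepsilon_jT^{-4z}X_j(z)\overline{L_j(s_j-\bar z)},\qquad |\varepsilon_j|=1,
\end{equation}
where
$$X_j(z)=T^{4z}\,\frac{\overline{\gamma_j(s_j-\bar z)}}{\overline{\gamma_j(s_j)}}\,\frac{\gamma_j(s_j)}{\gamma_j(s_j+z)}.$$
Thus $X_j(0)=1$ and $|X_j(iy)|=1$ for real $y$. For each parity, $X_j(z)=X(z;t_j)$ is a function of $z$ and $t_j$ only. It is holomorphic for $\Re z\le\frac1{20}$, and Stirling's formula gives
\begin{equation}\label{Stirling}
|X(z;t)|+T|\partial_tX(z;t)|\ll(1+|z|)^{O(1)}\qquad(t\asymp T,\ -6\le\Re z\le\tfrac1{20}).
\end{equation}

For a weight $W$ on $\R$, and $h$ as in Theorem \ref{T2}, define
$$D_j(W)=\sum_m\frac{c_j(m)}{m^{s_j}}W(\log m),\qquad \cM(W)=\sum_j\omega_jh\Big(\frac{t_j}T\Big)|D_j(W)|^2.$$
Fix $\rho\in C_c^\infty(-1,1)$ with $\sum_{\nu\in\Z}\rho(u-\nu)=1$, and put $W_\nu(u)=W(u)\rho(u-\nu)$. Let $\|\cdot\|_r$ be the norm of the Sobolev space $H^r(\R)$, so that $\sum_\nu\|W_\nu\|_r^2\asymp\|W\|_r^2$. Finally set
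$$u_0=2\log T,\qquad u_1=u_0-10\log\log T.$$
The first two theorems follow from the next two statements.

\begin{prop}\label{mean}
There is an integer $r$ such that the following hold for smooth $W$.

\textup{(a)} We have $\cM(W)\ll T^2\sum_{\nu\ge0}\|W_\nu\|_r^2(1+e^\nu/T^2)^{10}$.

\textup{(b)} If $W^{(i)}\ll1$ for $0\le i\le r$ and $W(u)=0$ for $u\ge u_1$, then
$$\cM(W)=\frac{h_0T^2}{\pi^2}\sum_{\ell,n}\frac{|A(1,\ell,n)|^2}{\ell^2n}|W(\log\ell^2n)|^2+O\Big(\frac{T^2}{\log T}\Big).$$
\end{prop}

\begin{lem}\label{RS}
We have $\mathfrak a>0$, and $\sum_{\ell^2n\le x}|A(1,\ell,n)|^2=\mathfrak ax+O(x^{1-\eta})$ for some $\eta>0$.
\end{lem}

\subsection{Weights of arbitrary length}
Fix $r'$ sufficiently large in terms of $r$. For compactly supported $W$ we have
$$D_j(W)=\frac1{2\pi}\int_\R L_j(s_j+iy)\widehat W(y)\,dy,$$
and this formula extends $D_j$ continuously to $H^{r'}(\R)$.

\begin{lem}\label{all}
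For every $W\in H^{r'}(\R)$ we have $\cM(W)\ll T^2\|W\|_{r'}^2$.
\end{lem}

\begin{proof}
We may assume $W\in C_c^\infty(\R)$. Proposition \ref{mean}(a) handles $\sum_{\nu\le u_0}W_\nu$. Put $\widetilde W(z)=\int W(u)e^{uz}du$. Mellin inversion and \eqref{FE} give $D_j(W_\nu)=\varepsilon_j\overline{D_j(W_\nu^*)}$, where
\begin{equation}\label{dual}
\overline{W_\nu^*(u)}=\frac1{2\pi i}\int_{(-6)}\widetilde{W_\nu}(z)X(z;t)e^{(u-2u_0)z}\,dz
\end{equation}
and $t=t_j$. We use the line $\Re z=-6$ or $\Re z=\frac1{20}$. By \eqref{Stirling}, the functions $W_\nu^*$ and $T\partial_tW_\nu^*$ and their first $r$ derivatives are
$$\ll\|W_\nu\|_{r'}\min(e^{v/20},e^{-6v}),\qquad v=u+\nu-2u_0.$$
If $\nu>u_0$ then $e^u/T^2\le e^v$. By Young's convolution inequality, the bound in Proposition \ref{mean}(a) is therefore $O(T^2\|W\|_{r'}^2)$ for $W^*=\sum_{\nu>u_0}W_\nu^*$, and also for $T\partial_tW^*$. It remains to remove the dependence of $W^*$ on $j$. For each parity,
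\begin{equation}\label{Sob}
\sup_{t\asymp T}|D_j(W^*)|^2\ll\frac1T\int_{t\asymp T}\big(|D_j(W^*)|^2+|D_j(T\partial_tW^*)|^2\big)\,dt.
\end{equation}
Summing over $j$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $V(u)=\sum_{\nu\le u_0}\rho(u-\nu)$. Then $\widetilde V$ continues from $\Re z>0$ to $\mathbb C$, with only a simple pole at $0$, of residue $1$. Shifting the contour gives
\begin{equation}\label{AFE}
L_j(s_j)=D_j(V)+\varepsilon_j\overline{D_j(V^*)},
\end{equation}
where $V^*$ is given by \eqref{dual} with $-\widetilde V$ in place of $\widetilde{W_\nu}$. For $u\le u_0$ we move that integral to $\Re z=\frac1{20}$, and the pole contributes $1$. So $V^*-V$, $T\partial_tV^*$ and their derivatives are $\ll\min(e^{v/20},e^{-6v})$ with $v=u-u_0$. By \eqref{Sob} and Proposition \ref{mean}(a), the weighted mean square of $D_j(V^*-V)$ is $O(T^2)$.

Let $V^\flat(u)=\sum_{\nu\le u_1-1}\rho(u-\nu)$. Proposition \ref{mean} and Lemma \ref{RS} give
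$$\cM(V-V^\flat)\ll T^2\log\log T,\qquad \cM(V^\flat)\sim\frac{2\mathfrak ah_0}{\pi^2}T^2\log T.$$
Since $|L_j(s_j)|\le2|D_j(V)|+|D_j(V^*-V)|$, Minkowski's inequality yields
$$\sum_j\omega_jh(t_j/T)|L_j(s_j)|^2\le(2\mathfrak ch_0+o(1))T^2\log T.$$
Take $h$ to be a close majorant of the indicator function of $[\epsilon,1]$. The same bound on dyadic intervals shows that $t_j\le\epsilon T$ contributes $O(\epsilon^2T^2\log T)$. Now let $\epsilon\to0$. \qed

\subsection{Proof of Theorem \ref{T2}}
Put $F_j(v)=D_j\big(w((\cdot-v)/H)\big)$ and $f_j(y)=L_j(s_j+iy/H)T^{2iy/H}$, so that
$$F_j(u_0+Hv)=\frac1{2\pi}\int f_j(y)\widehat w(y)e^{ivy}\,dy.$$
By Plancherel's formula, the integral in the theorem equals
\begin{equation}\label{split}
\frac2H\int_{-\infty}^{u_0}|F_j(v)|^2\,dv+\Delta_j,\qquad \Delta_j=\int_\R\operatorname{sgn}(v)|F_j(u_0+Hv)|^2\,dv.
\end{equation}
We have
$$\Delta_j=\frac{i}{2\pi^2}\,\mathrm{p.v.}\!\iint f_j(y)\overline{f_j(y')}\,\frac{\widehat w(y)\overline{\widehat w(y')}}{y-y'}\,dy\,dy'.$$
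By \eqref{FE}, $f_j(y)=\varepsilon_jX_j(iy/H)\overline{f_j(y)}$. Insert this, interchange $y$ and $y'$, and average the two expressions. The result is
$$\Delta_j=\frac i{4\pi^2}\iint f_j(y)\overline{f_j(y')}B_j(y,y')\,dy\,dy',$$
where
$$B_j(y,y')=\frac{\widehat w(y)\overline{\widehat w(y')}-\overline{\widehat w(y)X_j(iy/H)}\,\widehat w(y')X_j(iy'/H)}{y-y'}.$$
The numerator vanishes on the diagonal. By \eqref{Stirling} and Cauchy's estimates, the $B_j$ lie in a bounded set of Schwartz functions. Define $w_0$ by $\widehat{w_0}(y)=(1+y^2)^{-r'}$, and expand $B_j(y,y')/(\widehat{w_0}(y)\widehat{w_0}(y'))$ as a Fourier integral. This gives
$$\Delta_j\ll\int_\R\Big|D_j\Big(w_0\Big(\frac{\cdot-u_0}H-v\Big)\Big)\Big|^2\frac{dv}{1+v^2}.$$
By Lemma \ref{all}, the terms $\Delta_j$ contribute $O(HT^2)$ in total.

Suppose that $w$ is supported in $[-C,C]$, so that $F_j(v)=0$ for $v<-CH$. In the first term of \eqref{split}, the range $u_1-CH\le v\le u_0$ contributes $O(T^2(H+\log\log T))$, again by Lemma \ref{all}. By Proposition \ref{mean}(b) and Lemma \ref{RS}, the remaining range contributes
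$$\frac{2h_0T^2}{\pi^2}\big(\mathfrak au_1+O(H)\big).$$
This proves the theorem. \qed

\medskip
\noindent{\bf Notation.} We write $e(x)=e^{2\pi ix}$. Implied constants may depend on $\phi$ and on any fixed test functions or vectors. A quantity is negligible if it is $O_A(T^{-A})$ for every $A$.

\section{Coefficients on average}\label{S3}
Let $\pi$ be the automorphic representation attached to a Hecke--Maass cusp form for $SL(d,\Z)$, and suppose that $2\le k<d\le2k$. For a partition $\lambda$ with at most $d$ parts, let $s_\lambda(p)$ be the Schur polynomial in the Satake parameters of $\pi$ at $p$. By \cite{LRS}, these parameters have modulus between $p^{-\theta}$ and $p^\theta$, where $\theta=\frac12-\frac1{d^2+1}$, and the archimedean parameters have real parts in $[-\theta,\theta]$. For $1\le j\le d$ put
$$\varkappa_j=\min(j,k)-2\theta\min(j,d-j).$$
If $j>k$ then $d-j\le k-1$. Hence
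\begin{equation}\label{kappa}
\varkappa_j\ge1-2\theta\quad\text{for all }j,\qquad \varkappa_j\ge2-2\theta\quad\text{for }j>k.
\end{equation}

\begin{lem}\label{coeff}
Let $\beta$ be multiplicative, with $\beta(p^a)=\sum_{|\lambda|=a}c_p(\lambda)|s_\lambda(p)|^2$. Suppose that $0\le c_p(\lambda)\le p^{\lambda_{k+1}+\dots+\lambda_d}$, and that $c_p(\lambda)=1$ when $\lambda_{k+1}=0$. Then $\sum_{m\le x}\beta(m)=cx+O(x^{1-\eta})$ for some $c,\eta>0$.
\end{lem}

\begin{proof}
The choice $c_p\equiv1$ gives the coefficients $\beta_0$ of $L(\pi\times\widetilde\pi,s)$, for which this is the theorem of Rankin--Selberg and Landau. Write $\beta=\beta_0*\beta_1$, and fix $0<\eta<(1-2\theta)/2d$.

Suppose that the diagram of $\lambda$ has $m_j$ columns of height $j$. Any product of $j$ Satake parameters has modulus at most $p^{\theta\min(j,d-j)}$. Therefore
$$|s_\lambda(p)|^2p^{\lambda_{k+1}+\dots+\lambda_d}\,p^{-(1-\eta)|\lambda|}\ll\prod_j(1+m_j)^{O(1)}p^{-(\varkappa_j-j\eta)m_j}.$$
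Only diagrams with a column of height greater than $k$ contribute to $\beta-\beta_0$. By \eqref{kappa},
$$\sum_a|\beta(p^a)-\beta_0(p^a)|\,p^{-a(1-\eta)}\ll p^{-1-(1-2\theta)/2}.$$
The inverse Euler factor of $L(\pi\times\widetilde\pi,s)$ is a product of $d^2$ factors $1-\alpha p^{-s}$ with $|\alpha|\le p^{2\theta}\le p^{1-\eta}$. It follows that $\sum|\beta_1(m)|m^{\eta-1}<\infty$, which gives the asymptotic formula. The constant $c$ is positive because every Euler factor of $\sum\beta_1(m)/m$ is positive.
\end{proof}

When $d=4$ we have $A(1,p^b,p^a)=s_{(a+b,b,0,0)}(p)$. So Lemma \ref{RS} is the case $k=2$, with $c_p(\lambda)=0$ for $\lambda_3>0$.

\section{Reduction to major arcs}\label{S4}
For compactly supported $W$ put
$$a(\ell,n)=\frac{A(1,\ell,n)}{\sqrt{\ell^2n}}W(\log\ell^2n),\qquad S_\ell(x;W)=\sum_na(\ell,n)e(nx),$$
$$\cA(W;R,\delta)=\sum_{\ell\ge1}\ \sum_{1\le c\le R/\ell}\ \sum_{b\bmod c}\ \int_{|cx-b|\le\ell\delta}|S_\ell(x;W)|^2\,dx.$$
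Here $b$ need not be coprime to $c$.

\begin{lem}\label{arcs}
There is an integer $r$ with the following property. If $R,\delta>0$ and $W\in C_c^\infty(\R)$ vanishes for $u>\log(R/\delta)$, then
$$\cA(W;R,\delta)\ll\big((R\delta)^{3/4}+R\delta\big)\|W\|_r^2.$$
\end{lem}

\subsection{Proof of Proposition \ref{mean}}
The pieces $W_\nu$ with $\nu<0$ do not affect $D_j(W)$. If $e^\nu>T^3$, then trivially
$$D_j(W_\nu)\ll e^{3\nu/2}\|W_\nu\|_r\le(e^\nu/T^2)^{9/2}\|W_\nu\|_r,$$
which suffices for (a) by Cauchy--Schwarz. We discard both kinds of pieces.

We replace $h(t/T)$ by the entire function
$$h_T(t)=\frac1{\sqrt{\pi T}}\int h(\tau/T)e^{-(t-\tau)^2/T}\,d\tau.$$
On the real line it is nonnegative and equals $h(t/T)+O(1/T)$. Unless $t\asymp T$, it is exponentially small in $T+|t|$. Thus (a) for these weights implies (a) as stated, and then (a) shows that the replacement costs $O(T\log T)$ in (b).

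Kuznetsov's formula \cite[Theorem 2.2]{Mo} says that, for $f$ even, entire and rapidly decreasing in horizontal strips,
\begin{multline*}
\sum_j\omega_jf(t_j)\lambda_j(m)\lambda_j(n)+\frac1\pi\int_\R f(t)\frac{\tau_t(m)\tau_t(n)}{|\zeta(1+2it)|^2}\,dt\\
=\frac{\mathbf 1_{m=n}}{\pi^2}\int_\R f(t)\,t\tanh(\pi t)\,dt+\sum_{c\ge1}\frac{S(m,n;c)}c\check f\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{multline*}
Here $\tau_t(n)=\sum_{ab=n}(a/b)^{it}$, and by the Mehler--Sonine formula
\begin{align*}
\check f(x)&=\frac{2i}\pi\int_\R\frac{J_{2it}(x)f(t)\,t}{\cosh\pi t}\,dt\\
&=\frac2{\pi^2}\int_\R\cos(x\cosh v)\int_\R f(t)\,t\tanh(\pi t)e^{2itv}\,dt\,dv.
\end{align*}
We take $f(t)=h_T(t)\varrho^{it}+h_T(-t)\varrho^{-it}$ with $\varrho=\ell_2^2n/(\ell_1^2m)$, multiply by $a(\ell_1,m)\overline{a(\ell_2,n)}$, and sum. Up to a negligible error, the cuspidal term is the moment we want. Put
$$\kappa(v)=\int_\R h_T(t)\,t\tanh(\pi t)e^{2itv}\,dt.$$
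Replacing $\tanh$ by $1$ gives
\begin{equation}\label{kernel}
\kappa(v)=e^{-Tv^2}\int h(\tau/T)(\tau+iTv)e^{2i\tau v}\,d\tau+O_A\Big(\frac{T^{-A}}{1+v^2}\Big).
\end{equation}
So the range $|v|>1$ is negligible, and $\kappa(v)\ll T^2(1+T|v|)^{-10}$ for $|v|\le1$.

\smallskip
\emph{The diagonal.} This term is
$$\frac2{\pi^2}\sum_{n,\ell_1,\ell_2}a(\ell_1,n)\overline{a(\ell_2,n)}\,\kappa(\log(\ell_2/\ell_1)).$$
The part $\ell_1=\ell_2$ is the main term in (b). By Lemma \ref{RS} it is $O(T^2\|W\|_r^2)$. Since $\sum_{\ell_2\ne\ell_1}|\kappa(\log(\ell_2/\ell_1))|\ll T\ell_1$, the rest is
$$\ll T\sum_{\ell,n}\ell\,|a(\ell,n)|^2\ll T\sum_\nu e^{\nu/2}\|W_\nu\|_r^2.$$
This is acceptable in both (a) and (b).

\smallskip
\emph{The continuous spectrum.} This term is
$$\frac2\pi\int_\R\frac{h_T(t)}{|\zeta(1+2it)|^2}\Big|\sum_b\frac{A(1,1,b)}{b^{1/2+2it}}\sum_a\frac{A(1,1,a)}{\sqrt a}W(\log ab)\Big|^2dt.$$
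It is nonnegative, so we may drop it in (a). Consider (b). The piece $W_\nu$ contributes to the sum over $a$ only if $e^{\nu+1}>b$. It then contributes $O((b/e^\nu)^{1/2})$ by a contour shift, because $L(\phi,s)$ is entire. So the sum over $a$ is $O(1)$. The mean value theorem for Dirichlet polynomials and the bound $1/\zeta(1+2it)\ll\log T$ now give
$$\ll(\log T)^2(T\log T+e^{u_1})\ll T^2/\log T.$$

\smallskip
\emph{The Kloosterman sums.} Let $\mathcal O(W,W')$ be this term, viewed as a sesquilinear form in two weights. Suppose that both weights vanish for $u>\log N$, where $N\ll T^3$. We have
$$\check f\Big(\frac{4\pi\sqrt{mn}}c\Big)=\frac4{\pi^2}\int_\R\kappa(v)\cos\Big(2\pi\frac{\ell_1^2me^v+\ell_2^2ne^{-v}}{c\ell_1\ell_2}\Big)dv.$$
Moving the Bessel integral to $\Im t=-9/20$ gives $\check f(x)\ll T^4x^{9/10}$ for $x\le1$. With Weil's bound, this allows us to assume $c\le T^{O(1)}$.

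Next suppose that $c\ell_1\ell_2>C_0N/T$, with $C_0$ a large constant, and insert \eqref{kernel}. On $|v|\le1$ the phase has first derivative $\asymp T$ and higher derivatives $O(T)$. Each integration by parts saves $T^{1/2}$, so these terms are negligible. Opening the Kloosterman sum, we bound the remaining terms by a constant times
\begin{multline*}
\sum_\pm\sum_{c\ell_1\ell_2\le C_0N/T}\frac1c\sum_{\substack{a\bmod c\\(a,c)=1}}\int_{-1}^1|\kappa(v)|\,
\Big|S_{\ell_1}\Big(\frac{a\ell_2\pm\ell_1e^v}{c\ell_2};W\Big)\Big|\\
\times\Big|S_{\ell_2}\Big(-\frac{\bar a\ell_1\pm\ell_2e^{-v}}{c\ell_1};W'\Big)\Big|\,dv.
\end{multline*}

Apply Cauchy--Schwarz, with weight $\ell_1/\ell_2$ on the first square and $\ell_2/\ell_1$ on the second. In the first factor put
$$c'=c\ell_2,\qquad b=a\ell_2\pm\ell_1,\qquad x=(a\ell_2\pm\ell_1e^v)/c'.$$
Then $|dx|\asymp\ell_1dv/c'$ and $|c'x-b|=\ell_1|e^v-1|$. Given $\ell_1$ and the sign, the pair $(c',b\bmod c')$ determines $\ell_2=\gcd(c',b\mp\ell_1)$, and hence $c$ and $a$. So the square of this factor is
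$$\ll T^2\sum_{B=1,2,4,\dots}B^{-10}\cA\Big(W;\frac{C_0BN}T,\frac BT\Big)\ll T^2\Big(\Big(\frac N{T^2}\Big)^{3/4}+\frac N{T^2}\Big)\|W\|_r^2,$$
by Lemma \ref{arcs}. The second factor is treated in the same way.

Finally, group the terms of $\mathcal O(W,W)=\sum_{\nu,\nu'}\mathcal O(W_\nu,W_{\nu'})$ according to $\max(\nu,\nu')$, summing over the smaller index inside the form. We obtain
$$\mathcal O(W,W)\ll T^2\|W\|_r\sum_\nu\|W_\nu\|_r\Big(\Big(\frac{e^\nu}{T^2}\Big)^{3/4}+\frac{e^\nu}{T^2}\Big)+\|W\|_r^2.$$
This suffices for (a) by Cauchy--Schwarz. In (b) it is $O(T^2(\log T)^{-7})$. \qed

\subsection{Outline of the proof of Lemma \ref{arcs}}\label{outline}
Take $\ell=1$, and let $W$ be concentrated at one scale $n\asymp N$. The arcs $|cx-b|\le Z/N$ with $c\le Z$ have total length about $Z^2/N$. We must show that $|S_1|^2$ gives them no more than this share of its mass.

For reduced fractions the large sieve gives $1+Z^2/N$, which is enough when $N\le Z^2$. For larger $N$ one would use Voronoi summation to exchange $N$ with $Z^4/N$. Doing this one modulus at a time brings in divisor sums, and these cost $T^\epsilon$.

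We instead write the whole mean square as an integral over $GL(4)$. It counts orthogonal pairs consisting of a lattice vector of length $X=N^{1/4}$ and a dual vector of length $Y=Z/X$. Transposition interchanges $X$ and $Y$ exactly, so we may assume $X\le Y$. We then count the dual vectors by volume. The count is too large only when a much shorter dual vector exists, and that event is measured by the same integral with a smaller $Y$. This gives an inequality that closes on itself.

\section{A substitute for Voronoi summation}\label{S5}
Let $G=GL(d)$, and let $\pi$ come from a Hecke--Maass cusp form for $SL(d,\Z)$. Let $\varphi\in\pi$ be any smooth $G(\widehat\Z)$-invariant vector. Put $G^1=\{g\in G(\A):|\det g|=1\}$. Let $\psi$ be the standard character of $\Q\bs\A$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ for upper unipotent $u$. For a unipotent group $U$, give $[U]=U(\Q)\bs U(\A)$ volume one. We identify $\Q^k$ with the span of the column vectors $e_1,\dots,e_k$. A finite adelic vector is \emph{primitive} if it lies in $\Z_p^d\smallsetminus p\Z_p^d$ for every $p$.

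Let $V_k$ be the group of upper unipotent matrices whose top left $k\times k$ block is the identity, and let $P_k=GL(k)\ltimes V_k$. For $0\le k<d$ put
$$\varphi_k(g)=\int_{[V_{k+1}]}\varphi(ug)\overline{\psi(u)}\,du,\qquad d\mu_k=|\varphi_k(g)|^2\,dg\quad\text{on }P_k(\Q)\bs G^1.$$
Thus $\varphi_{d-1}=\varphi$, and $\varphi_0=\cW$ is the Whittaker function. By cuspidality, the Fourier expansion along column $k+1$ is
$$\varphi_k(g)=\sum_{\gamma\in P_{k-1}(\Q)\bs P_k(\Q)}\varphi_{k-1}(\gamma g).$$
So if $F\ge0$ is left invariant under $P_k(\Q)V_k(\A)$, Parseval's identity gives
\begin{equation}\label{Pars}
\int F\,d\mu_k=\int F\,d\mu_{k-1}.
\end{equation}

Let $x(g)=\|e_d^tg_\infty\|$ if $e_d^tg_f$ is primitive, and $x(g)=\infty$ otherwise. For $1\le k<d$ and $q\in\Q$ define
$$\cN_k^q(g,Y)=\#\{\xi\in\Q^k+qe_{k+1}:\ g_f^{-1}\xi\text{ primitive},\ \|g_\infty^{-1}\xi\|\le Y\},$$
$$\cJ_k^q(X,Y)=\cJ_k^q(X,Y;\varphi)=\int_{x(g)\le X}\cN_k^q(g,Y)\,d\mu_k(g).$$
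The following is our main estimate. It is proved in \S\ref{S6}.

\begin{prop}\label{count}
If $2\le k<d\le2k$, then $\cJ_k^q(X,Y)\ll(XY)^k$, uniformly for $X,Y>0$ and $q\in\Q$.
\end{prop}

We first record some easy bounds. Since $\sum_q\cN_k^q=\cN_{k+1}^0$, identity \eqref{Pars} gives
\begin{equation}\label{sumq}
\sum_{q\in\Q}\cJ_k^q(X,Y)=\cJ_{k+1}^0(X,Y)\qquad(k\le d-2).
\end{equation}
Each $g\in G(\Q)\bs G^1$ determines a unimodular lattice in $\R^d$. The quantity $\cJ_{d-1}^q(X,Y)$ is the integral of $|\varphi|^2$ against the number of pairs $(v,\xi)$ of primitive vectors in this lattice and its dual with $\|v\|\le X$, $\|\xi\|\le Y$ and $v\xi=q$. A lattice with minimum $\lambda_1$ has $O((X/\lambda_1)^A)$ nonzero vectors of length at most $X$, for any $A\ge d$. Since $\varphi$ decays rapidly, \eqref{Pars} and \eqref{sumq} give
\begin{equation}\label{triv}
\mu_k\{x(g)\le X\}\ll X^d,\qquad \cJ_k^q(X,Y)\ll_{A,B}X^AY^B\quad(A,B\ge d).
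\end{equation}

Let $\mathrm w$ be the antidiagonal matrix with alternating entries $\pm1$. Put $\iota(g)=\mathrm w\,{}^tg^{-1}\mathrm w^{-1}$ and $\widetilde\varphi=\varphi\circ\iota\in\widetilde\pi$. The next lemma is a mean square form of the exchange of unipotent subgroups used for Rankin--Selberg functional equations; see \cite{Co}.

\begin{lem}\label{symm}
We have $\cJ_k^q(X,Y;\varphi)=\cJ_k^q(Y,X;\widetilde\varphi)$.
\end{lem}

\begin{proof}
For $k=d-1$ this follows from the description by pairs. Suppose $k\le d-2$. Let $U_{i,j}$ be the group of upper unipotent matrices whose diagonal block with indices $i,\dots,j$ is the identity. For $j-i\ge2$ let $G_{i,j}=GL(j-i-1)\ltimes U_{i+1,j-1}$, where the first factor occupies the indices $i+1,\dots,j-1$.

Let $F(g)$ be the indicator function of the conditions that $x(g)\le X$, that $g_f^{-1}e_1$ is primitive, and that $\|g_\infty^{-1}e_1\|\le Y$. It is left invariant under every $G_{i,j}(\A)$. With $E_{ij}$ the elementary matrix, put
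$$\varphi_{i,j}^q(g)=\int_{\Q\bs\A}\int_{[U_{i,j}]}\varphi\big(u(1+zE_{ij})g\big)\overline{\psi(u)\psi(qz)}\,du\,dz,$$
$$J_{i,j}=\int_{G_{i,j}(\Q)\bs G^1}|\varphi_{i,j}^q(g)|^2F(g)\,dg.$$

We claim first that $\cJ_k^q(X,Y)=J_{1,k+2}$. Fold the integral defining $\cJ_k^q$ to $P_{k+1}(\Q)\bs G^1$. The integrand becomes a sum over nonzero rows $\mathbf n$ and nonzero columns $\xi$ in $\Q^{k+1}$ with $\mathbf n\xi=q$. Each term carries the squared modulus of the $\mathbf n$th Fourier coefficient of $\varphi_{k+1}$ along column $k+2$. Now unfold to $\xi=e_1$, whose stabilizer is $G_{1,k+2}(\Q)$. The coefficients that remain are those with $\mathbf n_1=q$, which are the coefficients of $\varphi_{1,k+2}^q$. Parseval's identity proves the claim.

We claim next that $J_{i,j-1}=J_{i+1,j}$ when $j-i=k+2$. The group $U_{i+1,j-1}$ is generated by $U_{i,j}$ and a Heisenberg group. The coordinates of the latter are a row $\mathbf x\in\A^{k+1}$ in row $i$, a column $\mathbf y\in\A^{k+1}$ in column $j$, and the central entry $(i,j)$. The function $\varphi_{i,j}^0$ is invariant under this centre. It therefore has Fourier coefficients $c_{\mathbf m,\mathbf n}(g)$ with respect to the characters $\psi(\mathbf x\mathbf m+\mathbf n\mathbf y)$. By cuspidality they vanish if $\mathbf m=0$ or $\mathbf n=0$. Consider
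$$\int_{G_{i,j}(\Q)\bs G^1}\sum_{\mathbf n\mathbf m=q}|c_{\mathbf m,\mathbf n}(g)|^2F(g)\,dg.$$
Unfold to $\mathbf n=e_{k+1}^t$, whose stabilizer is $G_{i,j-1}(\Q)$. The coefficients that remain have $\mathbf m_{k+1}=q$, and are those of $\varphi_{i,j-1}^q$. By Parseval's identity the integral equals $J_{i,j-1}$. Unfolding to $\mathbf m=e_1$ shows in the same way that it equals $J_{i+1,j}$.

Hence $\cJ_k^q(X,Y;\varphi)=J_{d-k-1,d}$. The involution $\iota$ preserves $\psi$ and reverses the indices, so this equals $\cJ_k^{\pm q}(Y,X;\widetilde\varphi)$. The substitution $\xi\mapsto-\xi$ removes the sign.
\end{proof}

For the applications we restrict to $P_k$. Its left Haar measure is $dp=|\det g|^{k-d}\,du\,dg$ for $p=ug$ with $u\in V_k(\A)$ and $g\in GL(k,\A)$. Put
$$I_k^q(N,Z)=\int_{\substack{P_k(\Q)\bs P_k(\A)\\ N\le|\det p|^{-1}<2N}}|\varphi_k(p)|^2\cN_k^q(p,Z)\,dp.$$

\begin{lem}\label{restrict}
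There are a constant $C$ and finitely many vectors $\varphi'$, depending only on $\varphi$, such that for $1\le k<d$ and all $q,N,Z$,
$$I_k^q(N,Z)\ll\sum_{\varphi'}\cJ_k^q(CN^{1/d},CZN^{-1/d};\varphi').$$
\end{lem}

\begin{proof}
By the theorem of Dixmier and Malliavin \cite{DM}, $\varphi$ is a finite sum of vectors $\pi(f)\varphi'$ with $f\in C_c^\infty(G(\R))$. Let $\bar G=PGL(d,\A)$. Then $|\varphi_k(p)|^2\ll\sum_{\varphi'}\int_\Omega|\varphi_k'(pg)|^2dg$ for a compact set $\Omega=\Omega_\infty PGL(d,\widehat\Z)\subset\bar G$. For any $F\ge0$,
$$\int_{P_k(\Q)\bs P_k(\A)}\int_\Omega F(pg)\,dg\,dp\ll\int_{P_k(\Q)\bs\bar G}F(g)\,dg,$$
because $P_k(\A)\cap g\Omega^{-1}$ lies in a left translate of $P_k(\A)\cap\Omega\Omega^{-1}$.

Every element of $\bar G$ has a lift $g\in G^1$ with $x(g)<\infty$. The lift is unique up to $\{\pm1\}\times\widehat\Z^\times$, a compact open subgroup of the centre of $G^1$, so the measures agree up to a constant. The lift of $pg$ is obtained on multiplying by a real scalar of size $N^{1/d}$. It has $x\ll N^{1/d}$, and the vectors counted by $\cN_k^q(p,Z)$ acquire length $O(ZN^{-1/d})$.
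\end{proof}

\section{Proof of Proposition \ref{count}}\label{S6}
Consider the lattice of rank $k$
$$\Lambda(g)=g_\infty^{-1}(\Q^k\cap g_f\widehat\Z^d)\subset\R^d.$$
Its primitive vectors are the ones counted by $\cN_k^0$. We first show that its covolume satisfies
\begin{equation}\label{covol}
\int_{x(g)\le X}\frac{d\mu_k(g)}{\operatorname{covol}\Lambda(g)}\ll X^k.
\end{equation}
It is enough to treat the range $X/2<x(g)\le X$.

In adelic Iwasawa coordinates $g=ua\mathbf k$, the covolume is $|a_1\cdots a_k|^{-1}$. So by \eqref{Pars} we may replace $\mu_k$ by $\mu_0$. Write $a=a_db$. If $x(g)<\infty$, then $a_d$ is a unit at every prime and $x(g)=|\det b|^{-1/d}$. With $\delta_B$ the modular character, the integral is thus
$$\ll X^k\int_{|\det b|\asymp X^{-d}}|\cW(b\mathbf k)|^2\,|b_1\cdots b_k|\,\delta_B(b)^{-1}\,db\,d\mathbf k.$$

Shintani's formula says that $\cW_p(p^\lambda)=\delta_B(p^\lambda)^{1/2}s_\lambda(p)$ for dominant $\lambda$, and that $\cW_p(p^\lambda)=0$ otherwise. Take $\beta$ as in Lemma \ref{coeff}, with $c_p(\lambda)=p^{\lambda_{k+1}+\dots+\lambda_d}$. For fixed $b_\infty$, the finite places then contribute at most
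$$\sum_{m\asymp X^d|\det b_\infty|}\frac{\beta(m)}m\ll1.$$
At the real place put $y_j=|b_j/b_{j+1}|$. We use the standard estimate for a smooth Whittaker function in terms of its exponents \cite[\S15.2]{Wa}:
$$\cW_\infty(b\mathbf k)\ll_{\epsilon,A}\delta_B(b)^{1/2}\prod_{j<d}y_j^{-\theta\min(j,d-j)-\epsilon}(1+y_j)^{-A}.$$
Since $|b_1\cdots b_k|=\prod y_j^{\min(j,k)}$, the remaining integral is bounded by
$$\prod_{j<d}\int_0^\infty y^{\varkappa_j-2\epsilon}(1+y)^{-2A}\,\frac{dy}y.$$
This is finite by \eqref{kappa}, and \eqref{covol} follows.

Now fix $Q\ge1$, and put
$$S=\sup_{XY\le Q}\frac{\cJ_k^0(X,Y)}{(XY)^k}.$$
This is finite by \eqref{triv}. By Lemma \ref{symm} it is the same for $\varphi$ and for $\widetilde\varphi$.

Any two of the vectors counted by $\cN_k^q(g,Y)$ differ by a vector of $\Lambda(g)$ of length at most $2Y$. Let $\lambda_1\le\dots\le\lambda_k$ be the successive minima of $\Lambda(g)$. Minkowski's second theorem gives
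$$\cN_k^q(g,Y)\ll\prod_{i\le k}\Big(1+\frac Y{\lambda_i}\Big)\ll\frac{Y^k}{\operatorname{covol}\Lambda(g)}+\Big(1+\frac Y{\lambda_1}\Big)^{k-1}.$$
A shortest vector is primitive. Hence for any $B\ge1$,
$$\Big(1+\frac Y{\lambda_1}\Big)^{k-1}\ll B^{k-1}+\sum_{Z=B,2B,4B,\dots}Z^{k-1}\cN_k^0(g,Y/Z).$$
Integrate over $x(g)\le X$, and use \eqref{triv} and \eqref{covol}. For $XY\le Q$ we get
\begin{equation}\label{rec}
\cJ_k^q(X,Y)\ll(XY)^k+B^{k-1}X^d+\frac SB(XY)^k,
\end{equation}
with a constant independent of $B$, $Q$ and $q$.

If $X\le Y$ and $XY\ge1$, then $X^d\le(XY)^{d/2}\le(XY)^k$. If $X>Y$, we use Lemma \ref{symm} and apply \eqref{rec} to $\widetilde\varphi$. If $XY\le1$, we use \eqref{triv}. In all cases,
$$\cJ_k^q(X,Y)\le C\,(B^{k-1}+S/B)(XY)^k\qquad(XY\le Q)$$
for some $C=C(\varphi)\ge1$. Taking $q=0$ and $B=2C$ gives $S\le(2C)^k$. This bound is independent of $Q$, and the proposition follows for every $q$. \qed

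\section{Proof of Lemma \ref{arcs}}\label{S7}
Let $\cA^*$ be the part of $\cA$ with $(b,c)=1$.

\subsection{One scale}
We show that there is an $r$ such that
\begin{equation}\label{one}
\cA^*\big(w(\cdot-\nu);Z,Ze^{-\nu}\big)\ll Z^2e^{-\nu}\|w\|_r^2
\end{equation}
for all $\nu\in\R$, all $Z>0$, and all smooth $w$ supported in $[-1,1]$.

Take $d=4$ and $k=2$. Proposition \ref{count} and Lemma \ref{restrict} give $I_2^0(N,Z)\ll Z^2$. Apply Parseval's identity along the third column. With $P=P_1\cap GL(2)$, we obtain
\begin{equation}\label{GL2}
\int_{\substack{P(\Q)\bs GL(2,\A)\\|\det g|\asymp1/N}}\Big|\sum_{n\in\Q^\times}\cW(\diag(n,1,1,1)g)\Big|^2\cN_2^0(g,Z)\frac{dg}{|\det g|^2}\ll Z^2.
\end{equation}
Restrict the integral to $g_f\in\ell\,GL(2,\widehat\Z)$, for $\ell=1,2,\dots$, and to
$$g_\infty=\begin{pmatrix}1&x\\&1\end{pmatrix}\begin{pmatrix}y&\\&y'\end{pmatrix}\begin{pmatrix}1&\\z&1\end{pmatrix},\qquad 0\le x,z<1,\quad y>0,\quad1\le y'\le2.$$
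These elements are inequivalent under $P(\Q)$.

The Kirillov model of $\pi_\infty$ contains every smooth $\psi$-equivariant function on $GL(d-1,\R)$ with compact support modulo the upper unipotent group \cite[Proposition 5]{Ja}. So we may choose $\varphi$ such that, for $y'$ and $z$ as above, $\cW_\infty(g_\infty)=e(x)\,y\,w(\log y)$ if $y>0$, and $\cW_\infty(g_\infty)=0$ if $y<0$. Also $\cW_f(\diag(n\ell,\ell,1,1))=A(1,\ell,n)n^{-3/2}\ell^{-2}$ for integers $n\ge1$, and this vanishes for $n\notin\Z$.

Put $y=\ell^2e^{-\nu'}$. The sum in \eqref{GL2} is then $\ell e^{-\nu'}S_\ell(x;w(\cdot-\nu'))$. Moreover
$$|\det g|\asymp e^{-\nu'},\qquad dg\asymp\ell^{-2}e^{\nu'}\,dx\,d\nu'\,dy'\,dz.$$
For coprime $b,c$ and $\xi=\ell(be_1+ce_2)$, the vector $g_f^{-1}\xi$ is primitive, and
$$\|g_\infty^{-1}\xi\|\asymp e^{\nu'}|cx-b|/\ell+|c|\ell.$$
Hence \eqref{GL2} gives
$$\int_\nu^{\nu+1}\cA^*\big(w(\cdot-\nu');Z,Ze^{-\nu}\big)\,d\nu'\ll_wZ^2e^{-\nu}.$$

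Apply this to both $w$ and $w'$, and use Sobolev's inequality in $\nu'$. We obtain \eqref{one} with a constant depending on $w$. For each $\nu$ and $Z$, the square root of $e^\nu Z^{-2}\cA^*$ is a continuous seminorm on the Fr\'echet space of smooth functions supported in $[-1,1]$. We have just shown that these seminorms are pointwise bounded. The uniform boundedness principle now gives \eqref{one}.

\subsection{All scales}
Let $W$ be as in the lemma. Split $\cA^*(W;R,\delta)$ into the ranges $C\le c\ell<2C$, with $C\le R$ a power of $2$. In such a range $|x-b/c|\le\ell^2\delta/C$.

Consider first the part $\sum_{e^\nu\le C^2}W_\nu$ of $W$. Here $n\ll(C/\ell)^2$ and $c\le2C/\ell$. By the classical large sieve and Lemma \ref{RS}, this part contributes
$$\ll\sum_\ell\frac{\ell^2\delta}C\cdot\frac{C^2}{\ell^2}\sum_n|a(\ell,n)|^2\ll C\delta\|W\|_r^2.$$
The sum over $C$ is $O(R\delta\|W\|_r^2)$.

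For the other part, Cauchy--Schwarz gives
$$\Big|\sum_{e^\nu>C^2}S_\ell(x;W_\nu)\Big|^2\ll\|W\|_r^2\sum_{e^\nu>C^2}\big|S_\ell(x;W_\nu/\|W_\nu\|_r)\big|^2,$$
where zero pieces are omitted. Fix $\nu$ and put $N=e^\nu\ll R/\delta$. Only $C\le\min(R,\sqrt N)$ occur. By \eqref{one} with $Z=2N\delta$, the ranges with $C\le N\delta$ together contribute $O(N\delta^2)$.

If $C>N\delta$, then $|x-b/c|\le\ell^2/N$, and Sobolev's inequality gives
$$|S_\ell(x)|^2\ll\frac N{\ell^2}\int_{|x'-b/c|\le\ell^2/N}\Big(|S_\ell(x')|^2+\Big|\frac{\ell^2}NS_\ell'(x')\Big|^2\Big)dx'.$$
The function $\ell^2S_\ell'/N$ is a sum of the same kind, with the weight multiplied by $2\pi ie^{u-\nu}$. By \eqref{one} with $Z=2C$, this range contributes $\ll(N\delta/C)(C^2/N)=C\delta$.

Summing over $C$ and $\nu$, we find that
\begin{align*}
\cA^*(W;R,\delta)&\ll\|W\|_r^2\Big(R\delta+\sum_{e^\nu\ll R/\delta}\big(e^\nu\delta^2+\delta\min(R,e^{\nu/2})\big)\Big)\\
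&\ll\|W\|_r^2\,R\delta\log\Big(2+\frac1{R\delta}\Big).
\end{align*}
Finally, $\cA(W;R,\delta)=\sum_{m\ge1}\cA^*(W;R/m,\delta/m)$. The support condition on $W$ is the same for every $m$, so the lemma follows. \qed

This completes the proofs of Theorems \ref{T1} and \ref{T2}.

\section{Proof of Theorem \ref{T3}}\label{S8}
For $x\in\A^n$ let $u(x)=1+\sum_{i\le n}x_iE_{i,n+1}$. On $GL(n,\Q)\bs GL(n,\A)$ put
$$\Phi_x(g)=|\det g|^{-(d-n-1)/2}\varphi_n(g\,u(x)).$$
In this section $\|\cdot\|$ is the $L^2$ norm on that space. For an integer $q\ge1$, the group $V_n(\Q)$ acts transitively on $\Q^n+qe_{n+1}$. Unfolding therefore gives
$$\mathcal I_q(Z):=\sum_{N\in2^\Z}I_n^q(N,Z)=\int\|\Phi_x\|^2\,dx,$$
where the integral is over those $x$ for which $(qx_f,q)$ is primitive and $(qx_\infty,q)$ has length at most $Z$.

Let $Z\ge2$ and apply Lemma \ref{restrict}. By \eqref{triv}, the terms outside the range $Z^{-1}\le N^{1/d}\le Z^2$ contribute $O(1)$. By \eqref{sumq} this remains true after summing over $q$. There are $O(\log Z)$ other terms. Proposition \ref{count}, with $k=n$ or with $k=n+1$ and \eqref{sumq}, gives
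\begin{equation}\label{period}
\mathcal I_q(Z)\ll Z^n\log Z\ \ (d\le2n),\qquad\sum_q\mathcal I_q(Z)\ll Z^{n+1}\log Z\ \ (d\le2n+2).
\end{equation}

Let $q\le Q$ and $T=Q/q$. Fix a smooth $\chi\ge0$ on $\R^n$, supported near $0$, with $\chi(0)>0$. We use the Fourier transform $\widehat\Xi(v)=\int\Xi(x)\psi(vx)\,dx$ on $\A^n$. Let $\Xi_0$ have transform $\mathbf 1_{q\widehat\Z^n}(v_f)\chi(Tv_\infty)$, and let $\Xi$ be the restriction of $\Xi_0$ to those $x$ with $(qx_f,q)$ primitive. Then $\Xi(x)\ll_AQ^{-n}(1+|x_\infty|/T)^{-A}$. Put $F_v=\int\Phi_x\,\Xi(x)\overline{\psi(vx)}\,dx$. Plancherel's formula gives
\begin{equation}\label{upper}
\int_{\A^n}\|F_v\|^2\,dv\ll Q^{-2n}\sum_{i\ge1}2^{-(n+2)i}\,\mathcal I_q(2^iQ).
\end{equation}
By \eqref{period} and \eqref{upper}, it suffices to choose $\varphi$ so that
\begin{equation}\label{lower}
\|F_v\|^2\gg Q^{-2n}\mathfrak M_q(Q)
\end{equation}
on a set of $v$ of measure $\gg1$.

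Using the Kirillov model, choose $\varphi$ so that $\cW_\infty(ub)=\psi(u)\chi_1(b)$ for $u$ upper unipotent and $b$ lower triangular in $GL(n,\R)$, and $\cW_\infty=0$ on the rest of $GL(n,\R)$. Here $\chi_1\ge0$ is fixed, smooth and supported near $1$, with $\chi_1(1)>0$. We take $v=e_n^tg_0$, where $g_{0,f}\in GL(n,\widehat\Z)$ and $g_{0,\infty}$ is lower triangular and close to $1$. These $v$ form a set of positive measure, since $n\ge2$.

Let $\sigma\in\mathfrak F_n(q)$ with $C(\sigma,t)\le Q$. We choose $\varphi'\in\sigma\otimes|\det|^{it}$ through its $\bar\psi$-Whittaker function $\cW'$. At each prime we take the newvector with $\cW_p'(1)=1$. By \cite{Mi}, it satisfies Shintani's formula when $\lambda_n=0$, with the roots $\beta_{p,i}$ padded by zeros.

At infinity we take the analytic newvector of Jana and Nelson \cite[Theorem 7]{JN}. Its Kirillov norm is $1$, and there is a $\tau>0$, depending only on $n$, such that
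$$\Re\,\cW_\infty'(b)\gg1\qquad\text{if }|b-1|\le\tau\text{ and }|e_n^tb-e_n^t|\le\tau/T.$$
(Their statement includes the value of the central character at $b_{nn}$, which is $1+O(\tau)$ here.) The Rankin--Selberg formula shows that the squared Petersson norm of $\varphi'$ is $\asymp\mathfrak r(\sigma)$.

Now unfold as in the theory of Jacquet, Piatetski-Shapiro and Shalika; see \cite{Co}. Up to a factor of size one, $\int F_v(gg_0)\varphi'(g)\,dg$ is the value at $s=\frac12$ of the analytic continuation of
$$\int\cW(gg_0)\,\widehat\Xi\big((e_n^tg-e_n^t)g_0\big)\,\cW'(g)\,|\det g|^{s-(d-n)/2}\,dg,$$
taken over $GL(n,\A)$ modulo its upper unipotent subgroup.

A prime $p\nmid q$ contributes $L_p(\sigma\times\phi,s+it)$. If $p^a\|q$ with $a\ge1$, then $\widehat\Xi_p=\mathbf 1_{p^a\Z_p^n}-p^{-n}\mathbf 1_{p^{a-1}\Z_p^n}$. Let $K_1(p^a)\subset GL(n,\Z_p)$ be the subgroup with last row congruent to $e_n^t$ modulo $p^a$. The second term of $\widehat\Xi_p$ contributes nothing, because $\sigma_p$ has no nonzero $K_1(p^{a-1})$-invariant vector. By Cauchy's identity for Schur polynomials, the first contributes $\operatorname{vol}(K_1(p^a))L_p(\sigma\times\phi,s+it)$, and this volume is at least $p^{-an}$. At infinity the real part of the integral is $\gg T^{-n}$, provided the supports of $\chi$ and $\chi_1$ are small enough. Altogether,
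$$\Big|\int F_v(gg_0)\varphi'(g)\,dg\Big|\gg Q^{-n}|L(\sigma\times\phi,\tfrac12+it)|.$$
Plancherel's formula in $t$ and Bessel's inequality in $\sigma$ now give \eqref{lower}. \qed

\end{document}
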